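\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\LL}{\mathcal L}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\HH}{\mathcal H}
\newcommand{\dl}{d_{\log}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[The dimension of the space of geodesic laminations]
{The dimension of the metric space of geodesic laminations on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hausdorff dimension of the space of geodesic laminations on a
compact surface, for the $\dl$ metric of Zhu and Bonahon. For an orientable
surface of genus $g$ with $n$ boundary components, it is $6g-6+2n$. For a
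non-orientable surface of Euler characteristic at most $-2$, it lies strictly
between two consecutive integers. Whenever it is positive, the corresponding
Hausdorff measure is zero. This decides two conjectures of Zhu and Bonahon.
\end{abstract}

\maketitle

Throughout this article, $S$ is a compact connected surface with negative Euler
characteristic and $n\ge0$ boundary components. It need not be orientable. We
leave aside the pair of pants, the two-holed projective plane and the one-holed
Klein bottle, which carry only countably many geodesic laminations.

The geodesic laminations of $S$ form a compact space $\LL(S)$, with the Hausdorff
distance $d_{\mathrm H}$ between their lifts to the projective tangent bundle.
Zhu and Bonahon \cite{ZB} showed that this metric has Hausdorff dimension $0$,
and proposed to replace it by
\[
\dl=\frac1{\left|\log\min\{d_{\mathrm H},\frac14\}\right|},
\]
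whose Lipschitz class does not depend on the metric of $S$. They proved that the
Hausdorff dimension $\delta$ of $(\LL(S),\dl)$ satisfies
$2\le\delta\le9|\chi(S)|-1$. For laminations in the interior of the one-holed
torus or of the four-holed sphere, they showed in \cite{BZ} that the dimension is
$2$ and that the $2$--dimensional Hausdorff measure vanishes. They conjectured in
\cite{ZB} that, for every surface, $\delta$ is an integer and the
$\delta$--dimensional Hausdorff measure is zero. We know of no later progress on
these two conjectures, and our purpose is to decide both.

The relevant integer is the dimension
\[
D=3|\chi(S)|-n
\]
of the space of measured laminations in the interior of $S$.

\begin{theorem}\label{thm:or}
If $S$ is orientable of genus $g$, then $\delta=D=6g-6+2n$.
\end{theorem}

The first conjecture therefore holds for orientable surfaces. It fails for all
the other ones, with the single exception of the closed non-orientable surface
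$N_3$ of genus $3$.

\begin{theorem}\label{thm:nonor}
If $S$ is non-orientable and $\chi(S)\le-2$, then
\[
D-1<\delta<D.
\]
If $S=N_3$, then $\delta=2$.
\end{theorem}

The second conjecture holds without exception.

\begin{theorem}\label{thm:zero}
The $\delta$--dimensional Hausdorff measure of $(\LL(S),\dl)$ is zero.
\end{theorem}

These results come from an identification of $\delta$ with a growth exponent. The
norm $\|\phi\|$ of a mapping class $\phi$ is the total length of the images of a
fixed filling pair of curves; see Section~\ref{sec:mcg}. Let $M(r)$ be the number
of mapping classes of norm at most $r$. We write $f\asymp f'$ when $f/f'$ is
bounded between two positive constants.

\begin{theorem}\label{thm:growth}
For large $r$, both $M(r)$ and the number of $\dl$--balls of radius $1/r$ needed
to cover $\LL(S)$ are $\asymp r^\delta$. In particular, the box dimension of
$(\LL(S),\dl)$ is also equal to $\delta$.
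\end{theorem}

For orientable surfaces the estimate $M(r)\asymp r^D$ is not new, and much more
precise counting results are due to Mirzakhani \cite{Mir} and to Rafi and Souto
\cite{RS}. For non-orientable surfaces, Danthony and Nogueira \cite{DN} proved
that almost every measured lamination has a one-sided closed leaf, and Gendulphe
\cite{Gen} deduced that there are $o(L^D)$ simple closed geodesics of length at
most $L$. Our proof makes both statements quantitative.

\begin{corollary}\label{cor:curves}
Suppose that $S$ is non-orientable and $\chi(S)\le-2$. For large $L$:
\begin{enumerate}
\item the mapping class group orbit of any simple closed geodesic in the interior
of $S$ contains $\asymp L^\delta$ geodesics of length at most $L$;
\item the measured laminations of length at most $1$ with no one-sided closed
leaf of length at most $L$ form a set of Thurston measure $\asymp L^{\delta-D}$.
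\end{enumerate}
\end{corollary}

For the three-holed projective plane, Huang and Norbury \cite{HN} identified the
growth exponent of one-sided simple closed geodesics with a constant of Baragar
\cite{Bar}, and Magee \cite{Mag} obtained true asymptotics. Thus $\delta$ is
Baragar's constant for this surface, and $2.430<\delta<2.477$. We have no closed
formula for $\delta$ in the non-orientable case, and we do not prove the
asymptotic formula conjectured in \cite{Gen}. Two other results are close to
ours, although we do not use them. Khan \cite{Kha} proved purely exponential
growth of non-orientable mapping class groups for a path metric on a part of
Teichm\"uller space. Skripchenko and Troubetzkoy \cite{ST} showed that minimal
interval exchanges with flips do not have full Hausdorff dimension.

In Section~\ref{sec:cyl} we cover $\LL(S)$ by sets of diameter $O(1/r)$, which
are the images of finitely many models under mapping classes of norm $O(r)$. In
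Section~\ref{sec:pp} we use a definite proportion of these mapping classes to
build a Cantor set in $\LL(S)$. This follows the idea of Bishop and Jones
\cite{BJ} for Kleinian groups, and shows that $\delta$ is the growth exponent of
$M$. Sections~\ref{sec:vol} and~\ref{sec:dim} compare $M$ with the Thurston
measure. Section~\ref{sec:zero} proves Theorem~\ref{thm:zero}. There, Dehn twists
play the part that cusps play in Sullivan's work \cite{Sul} on the Hausdorff
measure of limit sets.

\section{Measured laminations and mapping classes}\label{sec:mcg}

Fix a hyperbolic metric on $S$ with geodesic boundary, and let $\widetilde S$ be
the universal covering. The letters $c$ and $C$ denote positive constants which
depend only on $S$ and on choices made once and for all. They may change from
line to line. Let $G$ be the group of isotopy classes of homeomorphisms of $S$.

The surface $N_3$ requires a convention. It contains a unique one-sided simple
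closed geodesic $\gamma_*$ with orientable complement, and every other simple
closed geodesic meets $\gamma_*$ at most once \cite[\S2]{Sch}. A measured
lamination with no closed leaf is a limit of weighted multicurves whose weights
tend to $0$, so it is disjoint from $\gamma_*$. For $S=N_3$, let $S_0$ be the
one-holed torus obtained by cutting along $\gamma_*$. For all other surfaces,
set $S_0=S$.

A \emph{curve} is a simple closed geodesic in the interior of $S_0$, and $\ML$ is
the space of measured laminations in the interior of $S_0$. The group $G$ acts on
$\ML$. The laminations whose minimal sublaminations are all closed leaves form a
countable set. Every other element of $\LL(S)$ contains the support of a non-zero
element of $\ML$.

The length $\ell$ and the intersection number $i$ are continuous and homogeneous
on $\ML$, and $\{\ell=1\}$ is compact. Hence
$i(\xi,\eta)\le C\ell(\xi)\ell(\eta)$. We have $i(\xi,\eta)=0$ exactly when the
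two supports do not cross; in particular $i(\gamma,\gamma)=0$ even for a
one-sided curve. Fix two-sided curves $\alpha$, $\beta$ which fill $S_0$; they
exist by \cite[Lemma~2.1]{EGPS}. By compactness,
\begin{equation}\label{eq:fill}
\ell(\xi)\asymp i(\xi,\alpha)+i(\xi,\beta).
\end{equation}

Let $T_\gamma$ be either Dehn twist about a two-sided curve $\gamma$. Ivanov's
inequality \cite[Lemma~4.2]{Iva}, applied in the orientation covering if
necessary and extended by continuity, states that
\begin{equation}\label{eq:iv}
\begin{split}
i(T_\gamma^j\xi,\eta)&\le|j|\,i(\xi,\gamma)\,i(\gamma,\eta)+i(\xi,\eta),\\
i(T_\gamma^j\xi,\eta)&\ge(|j|-2)\,i(\xi,\gamma)\,i(\gamma,\eta)-i(\xi,\eta)
\end{split}
\end{equation}
for all $\xi,\eta\in\ML$ and $j\in\mathbb Z$. As a consequence,
$T_\gamma^j\xi/|j|$ converges to $i(\xi,\gamma)\gamma$ as $|j|\to\infty$,
uniformly on compact subsets of $\ML$.

Define $\|\phi\|=\ell(\phi\alpha)+\ell(\phi\beta)$ for $\phi\in G$. From
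\eqref{eq:fill}, \eqref{eq:iv} and the invariance of $i$, we get
\begin{gather}
\|\phi^{-1}\|\asymp\|\phi\|,\qquad \ell(\phi\xi)\le C\|\phi\|\ell(\xi),\qquad
\|\phi\psi\|\le C\|\phi\|\|\psi\|,\label{eq:norm}\\
\|\phi T_\gamma^j\|\le C\|\phi\|+C|j|\,\ell(\gamma)\,\ell(\phi\gamma).
\label{eq:twnorm}
\end{gather}

Let $\nu$ be the $\delta$--dimensional Hausdorff measure of $(\LL(S),\dl)$.
Recall from \cite{ZB} that $0<\delta<\infty$.

\begin{lemma}\label{lem:lip}
The number $M(r)$ is finite for every $r$. For every $\phi\in G$ there is a
constant $A_\phi$ such that, for all distinct $\lambda,\lambda'\in\LL(S)$,
\[
\frac1{\dl(\phi\lambda,\phi\lambda')}\le
\frac{C\|\phi\|}{\dl(\lambda,\lambda')}+A_\phi.
\]
Consequently $\nu(\phi X)\ge c\|\phi\|^{-\delta}\nu(X)$ for every
$X\subset\LL(S)$.
\end{lemma}

\begin{proof}
Both pairs $(\alpha,\beta)$ and $(\phi\alpha,\phi\beta)$ of geodesics are in
minimal position, so $\phi$ has a representative sending the first to the second.
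The graph $\alpha\cup\beta$ carries $\pi_1(S_0)$. Therefore the images of a fixed
generating set of this group move some point $x\in\widetilde S$ by at most
$C\|\phi\|$. When $S=N_3$ we need one more generator, a glide reflection along a
lift of $\gamma_*$ whose square is in $\pi_1(S_0)$. Its image is a glide
reflection with the same translation length, and so moves $x$ by at most $C$ more
than its square does. It follows that $M(r)$ is finite, and that a lift of $\phi$
satisfies
\[
\dist(\widetilde\phi y,\widetilde\phi z)\le L\dist(y,z)+A,\qquad L=C\|\phi\|.
\]
In this proof, $A$ denotes constants which may depend on $\phi$.

Set $R=1/\dl(\phi\lambda,\phi\lambda')$, which we can assume to be large. In
$\widetilde S$, every leaf segment of $\phi\lambda$ of length $2R$ stays within
bounded distance of a leaf of $\phi\lambda'$. Since $\widetilde\phi$ is a
quasi-isometry, every leaf segment of $\lambda$ of length $2R/L-A$ stays within
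distance $A$ of a leaf of $\lambda'$. At its midpoint, its tangent line is then
within $A\mathrm e^{-R/L}$ of a tangent line of $\lambda'$. By symmetry
$d_{\mathrm H}(\lambda,\lambda')\le A\mathrm e^{-R/L}$, which gives the
inequality. It shows that $\phi^{-1}$ is $2L$--Lipschitz at small scales, and the
last statement follows.
\end{proof}

\begin{lemma}\label{lem:graph}
For every $k$ there are a constant $C_k$ and a finite family of graphs in $S$
with the following property. Let $\Gamma$ be a graph embedded in the interior of
$S$, with at most $k$ vertices and $k$ edges, with no vertex of valence $0$ or
$1$, and of length at most $r$, where $r\ge1$. Then $\Gamma$ is the image of a
graph of the family by a homeomorphism $\phi$ with $\|\phi\|\le C_kr$.
\end{lemma}

\begin{proof}
Say that a graph \emph{fills} if it is connected and its complementary regions
are discs and collars of boundary components. Take the union of $\Gamma$ with a
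fixed filling graph, perturbed to be transverse to $\Gamma$, and make this union
connected by adding at most $k$ arcs of bounded length. We obtain a filling graph
$\Gamma'\supset\Gamma$ of length at most $C_kr$.

As long as possible, erase an edge of $\Gamma'$ which is not in $\Gamma$, and
which either has a free end or separates a disc region from another region. The
graph still fills. When the process stops, each component of $S-\Gamma$ contains
either a single region or only collars. The number of regions is thus bounded,
and so is $|\chi(\Gamma')|$. After forgetting the bivalent vertices that are not
vertices of $\Gamma$, the graph $\Gamma'$ has boundedly many vertices and edges.

There are finitely many such pairs $(\Gamma',\Gamma)$ up to homeomorphism of $S$.
Choose a model for each. In each model, $\alpha$ and $\beta$ are homotopic to
fixed closed edge paths. If $\phi$ sends the model to $(\Gamma',\Gamma)$, then
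$\|\phi\|$ is at most a constant times the length of $\Gamma'$.
\end{proof}

\section{Cylinders and their graphs}\label{sec:cyl}

We use the train tracks of \cite[\S5]{ZB}. We always take them with switches of
valence at most $3$, and with no complementary M\"obius band without spikes. A
\emph{path} is a smooth edge path, and its length is its number of edges. Let
$\LL(\Theta)$ be the set of laminations weakly carried by the train track
$\Theta$. Each leaf of such a lamination is tracked by a unique bi-infinite path,
and the subpaths of these paths are said to be \emph{realized} by the lamination.
There are finitely many train tracks such that every lamination is strongly
carried by the fattening of one of them \cite[Lemma~8]{ZB}. All constants are
uniform over any fixed finite family of train tracks.

In the preimage $\widetilde\Theta\subset\widetilde S$, two paths which diverge
never meet again, and have distinct end points at infinity; see
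\cite[Lemma~20]{ZB} and \cite[\S1.5]{PH}. This gives the following
\emph{non-crossing rule}: if two leaves of a lamination share a maximal finite
path of $\widetilde\Theta$, the leaf which arrives on the left of the other also
departs on its left.

For an integer $r\ge1$, a \emph{cylinder of level $r$} is a class of the
equivalence relation on $\LL(\Theta)$ which consists in realizing the same paths
of length $2r+1$. There are finitely many of them, and they refine the cylinders
of lower levels. By \cite[Corollary~5]{ZB}, a cylinder of level $r$ has
$\dl$--diameter at most $C/r$, and two distinct cylinders of level $r$ in
$\LL(\Theta)$ are at distance at least $c/r$.

To a cylinder $Z$ of level $r$ we attach its \emph{Rauzy graph} $\tau$. The edges
of $\tau$ are the realized paths of length $2r+1$, and its vertices are those of
length $2r$, both taken up to reversal. The two ends of an edge are obtained by
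deleting its first or its last term. By the non-crossing rule, the realized paths
centered at a given edge or switch of $\Theta$ are ordered from left to right,
and these orders are compatible with truncation. Therefore $\tau$ embeds in a
fattening of $\Theta$, transversely to the ties, with each edge parallel to its
central term. In particular we can speak of smooth paths in $\tau$. This is
essentially the train track obtained by opening the zippers of \cite[\S3]{ZB}.

\begin{lemma}\label{lem:model}
Let $Z$ be a cylinder of level $r$, with graph $\tau$.
\begin{enumerate}
\item $Z$ is the set of laminations which are weakly carried by $\tau$ and pass
over each of its edges.
\item $\tau$ has at most $Cr$ edges. It has at most $C$ components, and at most
$C$ vertices of valence greater than $2$.
\item Forgetting bivalent vertices, we have $(\tau,Z)=\phi(\tau_0,Z_0)$, where
$\|\phi\|\le Cr$ and where $(\tau_0,Z_0)$ belongs to a finite family of models
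independent of $r$.
\end{enumerate}
In particular, there are at most $CM(Cr)$ cylinders of level $r$.
\end{lemma}

\begin{proof}
A bi-infinite path in $\tau$ is the sequence of the successive subpaths of length
$2r+1$ of its projection to $\Theta$. This proves (1).

Call an oriented realized path \emph{special} if it has two realized
continuations. For a given length, at most one special path ends at a given
switch. Indeed, suppose that there are two, and lift them so that they end at the
same switch of $\widetilde\Theta$. Continuing the left one to the right and the
right one to the left contradicts the non-crossing rule. Hence the number of
realized paths increases by at most $C$ when the length increases by $1$, and
$\tau$ has at most $C$ vertices of valence greater than $2$. A component with no
such vertex is a closed leaf, and a lamination has boundedly many closed leaves.
This proves (2).

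By (2), Lemma~\ref{lem:graph} applies to $\tau$, whose length is at most $Cr$. A
graph has finitely many smooth structures, and (1) describes $Z$ in a way which
is invariant under homeomorphisms. This proves (3).
\end{proof}

A \emph{cycle} of $\tau$ is a primitive closed smooth path, up to shift and
reversal. It is determined by its projection to $\Theta$, and we give the same
name to the corresponding closed geodesic. The cycle is \emph{short} if its
length is at most the level $r$.

\begin{lemma}\label{lem:short}
Let $Z$ be a cylinder of level $r$ with graph $\tau$, and let $\lambda\in Z$.
\begin{enumerate}
\item The short cycles are embedded and pairwise disjoint. In particular, there
are at most $C$ of them.
\item Every one-sided short cycle is a leaf of $\lambda$.
\item Let $\gamma$ be an oriented two-sided short cycle which is not a leaf of
$\lambda$. Then all the edges of $\tau$ which arrive on $\gamma$ do so from the
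same side, and all those which depart from $\gamma$ do so on the opposite side.
There is at least one edge of each kind.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that two short cycles of lengths $q$ and $q'$ share a vertex. Suitably
oriented, the two periodic paths of $\Theta$ have a common subpath of length
$2r\ge q+q'$, so they coincide by the theorem of Fine and Wilf on periodic words.
The same argument applies to two passages of one cycle through a vertex, because
a cycle is primitive and a smooth path is never its own reverse. This proves (1),
since the first Betti number of $\tau$ is bounded.

Let $\gamma$ be a short cycle of length $q$ which is not a leaf of $\lambda$, and
lift it to a bi-infinite path $\widetilde\gamma$ in $\widetilde\Theta$. The
\emph{run} of a leaf is the intersection of its path with $\widetilde\gamma$,
which we regard as an interval $[a,b]$. Every run is finite, since otherwise
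$\gamma$ would be in the closure of a leaf. Some run has length at least
$2r+1>2q$. By the non-crossing rule, if two runs $[a,b]$ and $[a',b']$ satisfy
$a<a'<b<b'$, then the second arrives on the side of $\widetilde\gamma$ opposite
to the one on which the first departs.

If $\gamma$ is one-sided, apply this to a run of length greater than $2q$ and to
its translates by $q$ and by $2q$. These two translates arrive from opposite
sides, a contradiction. This proves (2).

If $\gamma$ is two-sided, translations preserve the two sides. Given two runs of
length greater than $q$, possibly equal, we can translate the second so that
$b-q\le a'<b$, and then $a<a'<b<b'$. Hence all these runs arrive from one side
and depart on the other. An edge of $\tau$ which arrives on $\gamma$ or departs
from it records the beginning or the end of a run of length at least $2r>q$, and
lies on the corresponding side. Such edges exist because runs are finite. This
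proves (3).
\end{proof}

\section{The growth of the mapping class group}\label{sec:pp}

By \eqref{eq:fill} and compactness, there are closed cones $U$ and $W$ in
$\ML-\{0\}$, which are neighborhoods of $\alpha$ and $\beta$ respectively, and a
constant $c_0>0$ such that
\begin{equation}\label{eq:UW}
\frac{i(\xi,\eta)}{\ell(\xi)}+\frac{i(\zeta,\eta)}{\ell(\zeta)}\ge c_0\ell(\eta)
\qquad\text{for }\xi\in U,\ \zeta\in W,\ \eta\in\ML.
\end{equation}
Every non-zero element of $\ML$ can be moved into $U$, and into $W$, by twists
about $\alpha$ and $\beta$. Set
\[
U^+=\{\eta\ne0;\ i(\beta,\eta)\ge c_0\ell(\beta)\ell(\eta)\}.
\]
By \eqref{eq:UW}, $U^+$ contains every $\eta\neq0$ such that $i(\xi,\eta)=0$ for
some $\xi\in U$. In particular $U\subset U^+$.

The next lemma is a form of the extension lemma for groups with a contracting
element; compare \cite{Yan}.

\begin{lemma}\label{lem:prox}
There are a finite set $F\subset G$ and a constant $c_1>0$ such that, for every
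$\phi\in G$, some $\psi=a\phi b$ with $a,b\in F$ satisfies
\[
\psi U^+\subset U,\qquad \psi^{-1}\beta\in W,\qquad
\ell(\psi\xi)\ge c_1\|\psi\|\ell(\xi)\quad\text{for all }\xi\in U^+.
\]
\end{lemma}

A mapping class with these three properties will be called \emph{proximal}.

\begin{proof}
Choose $j_0$ with $T_\beta^{j_0}\alpha\in W$ and $T_\alpha^{j_0}\beta\in U$. Let
$a$ range over $\{1,T_\beta^{-j_0}\}$ and $b$ over $\{1,T_\alpha^{j_0}\}$. By
\eqref{eq:UW}, $\ell(\eta)$ is at most $C\max_a i(\eta,a^{-1}\alpha)$ and at most
$C\max_b i(\eta,b\beta)$. Thus
\[
\|\phi^{-1}\|\le C\max_b\ell(\phi b\beta)\le C\max_{a,b}i(a\phi b\beta,\alpha),
\]
and some $\phi_1=a\phi b$ satisfies $i(\phi_1\beta,\alpha)\ge c\|\phi_1\|$.

We show that $\psi=T_\alpha^j\phi_1T_\beta^j$ is proximal for a large $j$
independent of $\phi$. Let $\xi\in U^+$ and $\xi'=\phi_1T_\beta^j\xi$. By
\eqref{eq:iv} and \eqref{eq:norm},
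\[
i(\xi',\alpha)=i(T_\beta^j\xi,\phi_1^{-1}\alpha)\ge(cj-C)\|\phi_1\|\ell(\xi),
\qquad \ell(\xi')\le Cj\|\phi_1\|\ell(\xi).
\]
For large $j$ we thus have $i(\xi',\alpha)\ge c\ell(\xi')$, with $c$ independent
of $j$, $\phi$ and $\xi$. Therefore $\psi\xi=T_\alpha^j\xi'$ is in $U$ as soon as
$j$ is large enough. Moreover
$\ell(\psi\xi)\ge c\,i(\xi',\alpha)\ge c\|\phi_1\|\ell(\xi)$, and
$\|\psi\|\asymp\|\phi_1\|$ once $j$ is fixed. The same argument, with $\alpha$
and $\beta$ exchanged and $\phi_1$ replaced by its inverse, gives
$\psi^{-1}\beta\in W$.
\end{proof}

\begin{lemma}\label{lem:select}
For every $B\ge1$ there is $c_B>0$ with the following property. Let $\mathcal A$
be a set of mapping classes whose norms are between $r/B$ and $Br$. Then there
are $a,b\in F$ and $\mathcal A'\subset\mathcal A$, with
$\#\mathcal A'\ge c_B\#\mathcal A$, such that $a\phi b$ is proximal for every
$\phi\in\mathcal A'$, and
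\[
i(\phi b\xi,\phi'b\xi')>0
\]
for all distinct $\phi,\phi'\in\mathcal A'$ and all $\xi,\xi'\in U$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $B$. By Lemma~\ref{lem:prox}, one pair
$(a,b)$ makes $a\phi b$ proximal for a definite proportion of $\mathcal A$. Let
$\psi$ and $\psi'$ be two of these proximal elements, and suppose that
$i(\psi\xi,\psi'\xi')=0$ for some $\xi,\xi'\in U$ of length $1$. We claim that
$u=\psi^{-1}\psi'$ has bounded norm. Each $\psi$ is then in conflict with
boundedly many $\psi'$, and a greedy choice gives $\mathcal A'$.

Set $\zeta=\psi^{-1}\beta/r$ and $\zeta'=\psi'^{-1}\beta/r$. They belong to $W$,
and $u\zeta'=\zeta$. Their lengths are $\asymp1$, because
\[
C\|\psi\|\ge\ell(\psi^{-1}\beta)\ge c\,i(\beta,\psi\alpha)\ge c\,\ell(\psi\alpha)
\ge c\|\psi\|,
\]
and similarly for $\psi'$. Since $i(\xi,u\xi')=0$, inequality \eqref{eq:UW} gives
\[
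\ell(u\xi')\le C\,i(\zeta,u\xi')=C\,i(\zeta',\xi')\le C.
\]
For $\eta=\alpha$ or $\beta$, a second application of \eqref{eq:UW} gives
\[
\ell(u^{-1}\eta)\le C\bigl(i(\xi',u^{-1}\eta)+i(\zeta',u^{-1}\eta)\bigr)
=C\bigl(i(u\xi',\eta)+i(\zeta,\eta)\bigr)\le C.
\]
This proves the claim.
\end{proof}

Let $\widehat U\subset\LL(S)$ be the set of laminations which contain the support
of an element of $U$. It is compact, since the support of a limit of measured
laminations is contained in any Hausdorff limit of their supports. In the
situation of Lemma~\ref{lem:select}, the sets $\phi b\widehat U$ with
$\phi\in\mathcal A'$ are pairwise disjoint.

\begin{proposition}\label{prop:exp}
For $r\ge1$ we have $M(r)\le Cr^\delta$, and $\LL(S)$ is covered by at most
$Cr^\delta$ balls of radius $1/r$. The measure $\nu$ is finite, and
\[
\delta=\lim_{r\to\infty}\frac{\log M(r)}{\log r}.
\]
\end{proposition}

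\begin{proof}
Apply Lemma~\ref{lem:select} to the mapping classes with $r<\|\phi\|\le2r$. We
obtain proximal elements $\psi_1,\dots,\psi_k$ of norm at most $Cr$, with
$k\ge c(M(2r)-M(r))$, such that the compact sets $\psi_j\widehat U$ are disjoint
and contained in $\widehat U$. For each
$\omega\in\{1,\dots,k\}^{\mathbb N}$, choose
\[
\lambda_\omega\in\bigcap_{j\ge1}\psi_{\omega_1}\cdots\psi_{\omega_j}\widehat U.
\]
Suppose that $\omega$ and $\omega'$ first differ at the index $j+1$. Applying
Lemma~\ref{lem:lip} $j$ times, we get
$1/\dl(\lambda_\omega,\lambda_{\omega'})\le AL^j$, where $L=Cr\ge2$ and where $A$
does not depend on $j$. The map $\lambda_\omega\mapsto\omega$ is thus Lipschitz
onto the space of sequences with the metric $L^{-j}$, whose Hausdorff dimension
is $\log k/\log L$. Hence $k\le L^\delta$. Summing over dyadic values of $r$
gives $M(r)\le Cr^\delta$.

By Lemma~\ref{lem:model}, $\LL(S)$ is covered by at most $CM(Cr)$ balls of radius
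$1/r$. This gives the covering bound, the finiteness of $\nu$, and the inequality
$\delta\le\liminf\log M(r)/\log r$.
\end{proof}

\section{The Thurston measure of cylinders}\label{sec:vol}

In this section $S\ne N_3$. We recall the piecewise linear structure of $\ML$;
see \cite{PH,Hat}, and \cite{Gen} for non-orientable surfaces. There are finitely
many train tracks $\Theta$, which we call \emph{charts}, whose cones of
non-negative weight systems embed in $\ML$ and cover it. The Thurston measure
$\vol$ is a Lebesgue measure on those cones which have dimension $D$, and
vanishes on the other ones. It is invariant under $G$ and homogeneous of degree
$D$. If $\gamma$ is a two-sided curve, the set $\{\xi;\ i(\xi,\gamma)=0\}$ has
dimension $D-1$, as is seen by cutting along $\gamma$. It therefore has
measure~$0$.

For $t>0$, let $\Omega(t)\subset\ML$ consist of the measured laminations with no
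one-sided closed leaf of length at most $t$, and set
\[
V(t)=\vol\bigl(\Omega(t)\cap\{\ell\le1\}\bigr).
\]
This function is non-increasing. It is a positive constant for small $t$, and for
all $t$ when $S$ is orientable.

In a chart $\Theta$, write $|\xi|$ for the sum of the weights of $\xi$, so that
$|\xi|\asymp\ell(\xi)$. For a cylinder $Z\subset\LL(\Theta)$ of level $r$, let
$P_Z$ be the set of those $\xi\in\ML$ whose support is in $Z$, and set
$\Delta_Z=P_Z\cap\{|\xi|\le1\}$. By Lemma~\ref{lem:model}, $P_Z$ is identified
with the cone of positive weight systems on the graph $\tau$ of $Z$. The passage
from weights on $\tau$ to weights on $\Theta$ is linear and injective, and
preserves the sum of the weights. In particular $\Delta_Z$ is convex. Since there
are finitely many models, the closure of $P_Z$ is spanned by integral weight
systems $v_j$ on $\tau$ with bounded entries. Each $v_j$ is a sum of cycles, and
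$|v_j|\le Cr$. We say that $Z$ is \emph{full} if $\vol(\Delta_Z)>0$.

Let $K\ge4$ be an integer. A cylinder of level $Kr$ is \emph{stalled} if its
graph has a two-sided cycle of length at most $r$. It is \emph{balanced} if its
graph has no cycle of length at most $r$. The next estimate is in the spirit of
Kerckhoff's distortion estimates \cite{Ker}. Its main feature is that it holds in
every full cylinder.

\begin{lemma}\label{lem:stall}
There is a constant $C_0$, independent of $K$ and $r$, such that the stalled
cylinders of level $Kr$ occupy a proportion at most $C_0/K$ of $\Delta_Z$, for
every full cylinder $Z$ of level $r$.
\end{lemma}

\begin{proof}
A cycle which makes a subcylinder stalled comes from a two-sided short cycle
$\gamma$ of the graph $\tau$ of $Z$. There are at most $C$ of these by
Lemma~\ref{lem:short}, so we can fix $\gamma$. Let $q\le r$ be its length.

Because $Z$ is full, some element of $P_Z$ crosses $\gamma$, and
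Lemma~\ref{lem:short}(3) applies. Let $h(\xi)$ be the total weight of the edges
of $\tau$ which arrive on $\gamma$. This is a positive linear function on $P_Z$.
It is at least $1$ on one of the $v_j$, so its supremum $h_{\max}$ on $\Delta_Z$
is at least $c/r$.

Suppose that $\xi\in\Delta_Z$ realizes a path of length $2Kr+1$ along $\gamma$.
In $\tau$, the corresponding leaf follows $\gamma$ over at least $2(K-1)r$
consecutive edges. It thus passes at least $N=\lfloor2(K-1)r/q\rfloor$ times over
each edge of $\gamma$. Represent $\xi$ by foliated rectangles whose widths are
its weights on $\tau$. All arrivals are on one side of $\gamma$ and all
departures on the other, so each turn moves the leaf away from the first side by
exactly $h(\xi)$. Each of the $q$ edges of $\gamma$ therefore has weight at least
$(N-1)h(\xi)$, and
\[
1\ge|\xi|\ge q(N-1)h(\xi)\ge(2K-4)r\,h(\xi)\ge Kr\,h(\xi).
\]
Hence $h(\xi)\le(C/K)h_{\max}$.

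Finally, for $0<\varepsilon<1$, consider the homothety of ratio $1-\varepsilon$
centered at a point of $\overline{\Delta_Z}$ where $h=h_{\max}$. It sends
$\Delta_Z$ into $\overline{\Delta_Z}\cap\{h>\varepsilon h_{\max}\}$. The set
$\{h\le\varepsilon h_{\max}\}$ therefore occupies a proportion at most
$1-(1-\varepsilon)^D\le D\varepsilon$ of $\Delta_Z$.
\end{proof}

\begin{lemma}\label{lem:bal}
There is a constant $C_K$ such that, if $Z$ is a full cylinder of level $Kr$
which is not stalled, then for every $t>0$
\[
\vol\bigl(\Delta_Z\cap\Omega(t)\bigr)\le
C_K\vol(\Delta_Z)\,V\Bigl(\frac t{C_Kr}\Bigr).
\]
If $Z$ is balanced, then $\vol(\Delta_Z)\le C_Kr^{-D}$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $K$. Suppose first that $Z$ is balanced, so
that $|v_j|>r$ for every $j$. Write $Z=\phi Z_0$ as in Lemma~\ref{lem:model}. If
$\xi=\sum t_jv_j$ with $t_j\ge0$, then all the weights of $\xi$ on $\tau$ are at
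most $C\sum t_j\le C|\xi|/r$. Hence $\ell(\phi^{-1}\xi)\le C|\xi|/r$. The reverse
inequality follows from $\|\phi\|\le Cr$, so that
\[
\ell(\phi^{-1}\xi)\asymp|\xi|/r\qquad\text{on }P_Z.
\]
The cone $\phi^{-1}P_Z$ is one of finitely many cones of positive measure.
Therefore $\vol(\Delta_Z)\asymp r^{-D}$. In addition,
$\phi^{-1}(\Delta_Z\cap\Omega(t))$ is contained in
$\{\ell\le C/r\}\cap\Omega(t/Cr)$, which has measure $Cr^{-D}V(t/Cr)$. This proves
both statements.

If $Z$ is neither stalled nor balanced, its graph has a one-sided cycle of length
at most $r$. By Lemma~\ref{lem:short}, this cycle is a leaf of every element of
$P_Z$. The left-hand side is then zero for $t\ge Cr$. For $t<Cr$ the inequality
holds as soon as $C_K$ is large, because $V$ is a positive constant near $0$.
\end{proof}

Let $\mathcal Z_r$ be the set of the full cylinders of level $r$, in all the
charts, which have no one-sided short cycle. By Lemma~\ref{lem:short}, a cylinder
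has a one-sided short cycle exactly when its elements have a one-sided closed
leaf which passes over at most $r$ edges of the chart. Consequently
\begin{equation}\label{eq:sum}
\sum_{Z\in\mathcal Z_r}\vol(\Delta_Z)\le CV(cr),\qquad
V(t)\le C\sum_{Z\in\mathcal Z_r}\vol\bigl(\Delta_Z\cap\Omega(t)\bigr)
\quad\text{for }t\ge Cr.
\end{equation}

\begin{proposition}\label{prop:MV}
Fix an integer $K\ge\max\{4,2C_0\}$, and let $Q(r)$ be the number of cylinders of
level $Kr$ in all the charts. Then, for every integer $r\ge1$,
\begin{gather}
M(2r)-M(r)\le Cr^DV(cr),\label{eq:up}\\
c\,r^DV(Cr)\le Q(r)\le CM(Cr).\label{eq:low}
\end{gather}
\end{proposition}

\begin{proof}
Lemma~\ref{lem:select} provides at least $c(M(2r)-M(r))$ proximal elements $\psi$
of norm $\asymp r$, such that the cones $\psi U$ are disjoint. Each of these
cones meets $\{\ell\le1\}$ in a set of measure at least $cr^{-D}$, since this set
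contains $\psi(U\cap\{\ell\le c/r\})$. A closed leaf $\gamma$ of an element of
$U$ belongs to $U^+$, so $\ell(\psi\gamma)\ge cr$. Thus
$\psi U\subset\Omega(cr)$, and \eqref{eq:up} follows.

Let $Z\in\mathcal Z_r$. Its subcylinders of level $Kr$ which are not stalled are
balanced, and they occupy at least half of $\Delta_Z$ by Lemma~\ref{lem:stall}.
Each has measure at most $Cr^{-D}$ by Lemma~\ref{lem:bal}. With \eqref{eq:sum}
and Lemma~\ref{lem:model}, this gives \eqref{eq:low}.
\end{proof}

\begin{proposition}\label{prop:boot}
Let $0\le\kappa<1$, and suppose that $\liminf_{s\to\infty}s^\kappa V(s)=0$. Then
$V(t)=O(t^{-\kappa'})$ for some $\kappa'>\kappa$.
\end{proposition}

\begin{proof}
Choose $\kappa_1$ with $\kappa<\kappa_1<1$, and then $K\ge4$ with
$C_0K^{\kappa_1-1}\le\frac12$. Let $Z\in\mathcal Z_r$. For $\xi\in\Delta_Z$,
consider the first $j\ge0$ such that the cylinder of level $K^{j+1}r$ containing
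the support of $\xi$ is not stalled. By repeated use of Lemma~\ref{lem:stall},
this $j$ exists almost everywhere, and takes a given value on a proportion at
most $(C_0/K)^j$ of $\Delta_Z$. The set where it takes this value is a union of
non-stalled cylinders of level $K^{j+1}r$. Lemma~\ref{lem:bal} then gives
\[
\vol\bigl(\Delta_Z\cap\Omega(t)\bigr)\le C_K\vol(\Delta_Z)
\sum_{j\ge0}\Bigl(\frac{C_0}K\Bigr)^jV\Bigl(\frac t{C_KK^jr}\Bigr).
\]
Given $s\ge1$, choose an integer $r\asymp s$ such that $V(cr)\le V(s)$ in
\eqref{eq:sum}, and sum over $Z$. Since $V$ is non-increasing, we obtain a
constant $A\ge2$, depending on $K$, such that
\begin{equation}\label{eq:renew}
V(t)\le AV(s)\sum_{j\ge0}\Bigl(\frac{C_0}K\Bigr)^jV\Bigl(\frac t{AK^js}\Bigr)
\qquad\text{for }s\ge1,\ t\ge As.
\end{equation}

By hypothesis there is an $s\ge1$ with $2A(As)^\kappa V(s)<1$. Choose $\kappa'$
with $\kappa<\kappa'<\kappa_1$ and $2A(As)^{\kappa'}V(s)\le1$. Since $V$ is
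bounded, there is a $B$ such that $V(t)\le Bt^{-\kappa'}$ for $0<t\le As$. If
this inequality holds up to some $t_0\ge As$, then for $t_0\le t\le2t_0$
inequality \eqref{eq:renew} gives
\[
V(t)\le AV(s)\,B\Bigl(\frac{As}t\Bigr)^{\kappa'}
\sum_{j\ge0}\bigl(C_0K^{\kappa'-1}\bigr)^j\le Bt^{-\kappa'}.
\]
By induction, it holds for all $t$.
\end{proof}

\section{The Hausdorff dimension of $(\LL(S),\dl)$}\label{sec:dim}

\begin{proof}[Proof of Theorem~\ref{thm:or}]
The function $V$ is constant. Proposition~\ref{prop:MV} gives $M(r)\asymp r^D$,
and $\delta=D$ by Proposition~\ref{prop:exp}.
\end{proof}

We split the main statement of Theorem~\ref{thm:nonor} into its two inequalities.

\begin{lemma}\label{lem:upper}
If $S$ is non-orientable and $\chi(S)\le-2$, then $\delta<D$.
\end{lemma}

\begin{proof}
By the theorem of Danthony and Nogueira \cite{DN}, $\vol$--almost every element
of $\ML$ has a one-sided closed leaf. Hence $V(t)\to0$ as $t\to\infty$.
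Proposition~\ref{prop:boot} with $\kappa=0$ shows that $V(t)=O(t^{-\kappa'})$ for
some $\kappa'>0$, which we can take less than $1$. Then $M(r)=O(r^{D-\kappa'})$
by \eqref{eq:up}, and we conclude with Proposition~\ref{prop:exp}.
\end{proof}

The other inequality is a gap between the exponent of $G$ and that of a divergent
subgroup, as in the work of Dal'bo, Otal and Peign\'e \cite{DOP}.

\begin{lemma}\label{lem:lower}
If $S$ is non-orientable and $\chi(S)\le-2$, then $\delta>D-1$.
\end{lemma}

\begin{proof}
Choose a curve $\gamma$ such that the surface $Y$ obtained by cutting along
$\gamma$ is connected and orientable. Then $\chi(Y)=\chi(S)$. The integer $D(Y)$
is $D-1$ if $\gamma$ is one-sided, and $D-2$ if $\gamma$ is two-sided. Let
$H\subset G$ be the stabilizer of $\gamma$. We first show that, for large $r$,
\begin{equation}\label{eq:H}
\#\{h\in H;\ \|h\|\le r\}\ge cr^{D-1}.
\end{equation}

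By the orientable case, the orbit of a filling pair of curves of $Y$ contains at
least $cr^{D(Y)}$ pairs $(\alpha',\beta')$ of total length at most $r$. Apply
Lemma~\ref{lem:graph} to each graph $\gamma\cup\alpha'\cup\beta'$. We obtain a
mapping class $\phi$ of norm at most $Cr$, such that
$\phi^{-1}(\gamma,\alpha',\beta')$ belongs to a finite list of triples of curves.
For a definite proportion of the pairs, this triple is the same. After composing
on the right with one of finitely many mapping classes, we can assume that its
first term is $\gamma$. This gives $cr^{D(Y)}$ elements $h\in H$ of norm at most
$Cr$, which send a fixed pair of curves of $Y$ to distinct pairs. If $\gamma$ is
one-sided, this is \eqref{eq:H}. If it is two-sided, the products $hT_\gamma^j$
with $0\le j\le r$ are distinct, and have norm at most $Cr$ by
\eqref{eq:twnorm}. So \eqref{eq:H} holds in this case too.

Choose $f_1,f_2\in G$ with $f_1\gamma\in U$ and $f_2\gamma\in W$. By
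\eqref{eq:UW}, a mapping class which fixes these two curves has bounded norm.
Thus $H\cap fHf^{-1}$ is finite for $f=f_1^{-1}f_2$, and the map
$(h,h')\mapsto hfh'$ from $H\times H$ to $G$ has fibers of bounded size. By
\eqref{eq:norm} and \eqref{eq:H},
\[
M(r)\ge c\sum_{h\in H,\ \|h\|\le cr}\Bigl(\frac r{\|h\|}\Bigr)^{D-1}.
\]
The series $\sum_{h\in H}\|h\|^{-(D-1)}$ diverges, again by \eqref{eq:H}.
Therefore $M(r)/r^{D-1}$ tends to infinity. Since $M(r)\le Cr^\delta$, we have
$\delta>D-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonor}]
Only $S=N_3$ remains. Restriction to the one-holed torus $S_0$ preserves norms,
so it is a homomorphism with finite kernel from $G$ to the mapping class group of
$S_0$. Its image contains the Dehn twists, and hence has finite index. The
orientable case gives $M(r)\asymp r^2$, and $\delta=2$ by
Proposition~\ref{prop:exp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
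The upper bounds are in Proposition~\ref{prop:exp}. Suppose that $S\ne N_3$. We
claim that $V(t)\ge ct^{\delta-D}$ for large $t$. This is clear if $S$ is
orientable. Otherwise $\kappa=D-\delta$ lies strictly between $0$ and $1$. If the
claim failed, Proposition~\ref{prop:boot} and \eqref{eq:up} would give
$M(r)=O(r^{\delta-\varepsilon})$ for some $\varepsilon>0$, contradicting
Proposition~\ref{prop:exp}.

By \eqref{eq:low}, we conclude that $M(r)\ge cr^\delta$ and $Q(r)\ge cr^\delta$
for large $r$. A definite proportion of the cylinders counted by $Q(r)$ belong to
the same chart, and these are at mutual distance at least $c/r$. This gives the
lower bound for the covering number. For $S=N_3$ we have already estimated
$M(r)$, and we apply the last argument to the charts of $S_0$, which are also
train tracks in $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
The lower bound in (2) is the claim of the previous proof, and the upper bound
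follows from \eqref{eq:low}. By Lemma~\ref{lem:graph}, there are at most
$CM(CL)\le CL^\delta$ simple closed geodesics of length at most $L$. For the
lower bound in (1), choose a curve $\gamma\in U$ in the given orbit. By
Theorem~\ref{thm:growth}, there is a $B$ such that $M(r)-M(r/B)\ge cr^\delta$ for
large $r$. Lemma~\ref{lem:select} then provides $cr^\delta$ distinct curves
$\phi b\gamma$ of length at most $Cr$.
\end{proof}

\section{The Hausdorff measure of $(\LL(S),\dl)$}\label{sec:zero}

This section proves Theorem~\ref{thm:zero}. Recall that $\nu$ is finite, and that
$G$ preserves its null sets by Lemma~\ref{lem:lip}.

Let $\gamma$ be a two-sided curve, with a lift $\widetilde\gamma$ to
$\widetilde S$. A lamination \emph{winds more than $k$ times around} $\gamma$ if
some lift of a leaf crosses $\widetilde\gamma$, and has an orthogonal projection
to $\widetilde\gamma$ of length greater than $k\ell(\gamma)$. For a measured
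lamination, this refers to its support. The condition is open in $\ML$, since
every leaf of a limit is a limit of leaves. We will show that the laminations of
bounded winding, and those of unbounded winding, both form null sets.

\begin{lemma}\label{lem:wind}
For every $B$ there is a constant $C_B$ with the following property. If
$\theta\in G$ satisfies $\ell(\theta\beta)\le B\ell(\theta\alpha)$, and if $\mu$
winds more than $k+C_B$ times around $\alpha$, then $\theta\mu$ winds more than
$k$ times around $\theta\alpha$.
\end{lemma}

\begin{proof}
If two-sided curves $\gamma$ and $\gamma'$ have crossing lifts, the projection of
$\widetilde\gamma'$ to $\widetilde\gamma$ has length at most
$\ell(\gamma)+\ell(\gamma')+C$. Otherwise the lifts would be very close along a
segment longer than $\ell(\gamma)+\ell(\gamma')$. The commutator of the two
corresponding deck transformations, which is non-trivial, would then move a point
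by less than the systole of $S$.

Next, consider two geodesics which cross $\widetilde\gamma$. If the projection of
one lies in the interior of the projection of the other, then they cross. If they
cross, then their projections meet. Both facts are clear in the upper half-plane,
with $\widetilde\gamma$ vertical.

Let $\widetilde\beta$ be a lift of $\beta$ which crosses $\widetilde\alpha$. A
leaf which crosses $\widetilde\alpha$ with a projection longer than
$k'\ell(\alpha)$ crosses at least $k'-C$ consecutive translates of
$\widetilde\beta$ along $\widetilde\alpha$. Crossings are preserved by $\theta$.
The projection of the image leaf therefore meets $k'-C$ consecutive translates of
an interval of length at most $(B+C)\ell(\theta\alpha)$. Its length is at least
$(k'-B-C)\ell(\theta\alpha)$.
\end{proof}

Let $E_k$ be the set of laminations which contain the support of a non-zero
element of $\ML$, and which do not wind more than $k$ times around any two-sided
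curve.

\begin{proposition}\label{prop:bdd}
For every $k$, we have $\nu(E_k)=0$.
\end{proposition}

\begin{proof}
Suppose that $\nu(E_k\cap\LL(\Theta))>0$ for some train track $\Theta$. The
images of $\widehat U$ under $G$ cover $\LL(S)$ up to a countable set, so
$\nu(\widehat U)>0$. Constants in this proof may depend on $k$, but not on $r$.

By the definition of $\nu$, at least $cr^\delta$ cylinders of level $r$ meet
$E_k$ when $r$ is large. Lemma~\ref{lem:model} associates to them at least
$cr^\delta$ mapping classes $\phi$ of norm at most $Cr$. Since
$M(t)\le Ct^\delta$, we can discard those of norm at most a small multiple of
$r$, and assume that $\|\phi\|\asymp r$. For each $\phi$, choose $\mu\in\ML$ of
length $1$, supported in a lamination of $E_k$ which belongs to the corresponding
cylinder. The weights of $\mu$ on the graph of this cylinder are at most its
weights on $\Theta$, which are bounded. Hence $\ell(\phi^{-1}\mu)\le C$.

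Apply Lemma~\ref{lem:select}, and consider the resulting elements
$\theta=\phi b$. They form a set $\mathcal B_r$ of at least $cr^\delta$ mapping
classes of norm $\asymp r$, with these properties:
\begin{enumerate}
\item the sets $\theta\widehat U$ with $\theta\in\mathcal B_r$ are disjoint;
\item $\ell(\theta\xi)\ge cr\,\ell(\xi)$ for every $\xi\in U$;
\item for each $\theta\in\mathcal B_r$ there is $\mu_\theta\in\ML$ of length $1$,
with support in $E_k$, such that $\ell(\theta^{-1}\mu_\theta)\le C$.
\end{enumerate}
By (2), Lemma~\ref{lem:wind} applies to all these $\theta$ with the same $B$.

Take $f=T_\alpha^{j'}T_\beta^j$, where $j$ is such that $T_\beta^jU^+\subset W$
and where $j'$ is large. The elements of $fU^+$ cross $\alpha$, and are
projectively as close to $\alpha$ as we wish. Such a lamination has a leaf which
follows $\alpha$ very closely for a whole period, and this forces the leaves
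which cross $\alpha$ to do so at a very small angle. We can thus choose $j'$ so
that $fU^+\subset U$, and so that every element of $fU^+$ winds more than $k+C_B$
times around $\alpha$. Then
\begin{equation}\label{eq:tail}
\text{every element of $\theta fU^+$ winds more than $k$ times around
$\theta\alpha$.}
\end{equation}

Let $X_r$ be the union of the disjoint compact sets $\theta f^2\widehat U$ with
$\theta\in\mathcal B_r$. By Lemma~\ref{lem:lip}, $\nu(X_r)\ge c$. Since $\nu$ is
finite, some lamination $\lambda$ belongs to $X_r$ for infinitely many $r$. For
these $r$, there are $\theta_r\in\mathcal B_r$ and $\xi_r\in f^2U$ of length $1$
such that $\theta_r\xi_r$ is supported in $\lambda$. Set
$\eta_r=\theta_r\xi_r/\ell(\theta_r\xi_r)$. By (2) and (3),
\[
i(\eta_r,\mu_{\theta_r})=
\frac{i(\xi_r,\theta_r^{-1}\mu_{\theta_r})}{\ell(\theta_r\xi_r)}\le\frac Cr.
\]
Along a subsequence, $\eta_r$ and $\mu_{\theta_r}$ converge to non-zero limits
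$\eta$ and $\mu$. Then $\eta$ is supported in $\lambda$, and $i(\eta,\mu)=0$.

Now fix one of these values of $r$, and write $\theta=\theta_r$. Since $\eta$ and
$\theta\xi_r\in\theta f^2U$ are both supported in $\lambda$, their intersection
number is zero. Hence $\eta\in\theta f^2U^+\subset\theta fU$. As $i(\eta,\mu)=0$,
it follows in the same way that $\mu\in\theta fU^+$. By \eqref{eq:tail}, $\mu$
winds more than $k$ times around $\theta\alpha$. This is an open condition, and
$\mu$ is a limit of measured laminations with support in $E_k$. We have reached a
contradiction.
\end{proof}

Let $E_\infty$ be the set of laminations which, for every $k$, wind more than $k$
times around some two-sided curve.

\begin{proposition}\label{prop:unbdd}
We have $\nu(E_\infty)=0$.
\end{proposition}

\begin{proof}
It suffices to consider those $\lambda\in E_\infty$ which are strongly carried by
the fattening $\Phi$ of a fixed train track $\Theta$. Let $k\ge1$ be an integer.
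If $\lambda$ winds sufficiently many times around $\gamma$, then one of its
leaves stays as close to $\gamma$ as we wish during $2k+2$ periods. Now $\lambda$
is compact, contained in the interior of $\Phi$ and transverse to the ties. We
can therefore find a two-sided curve $\gamma$ which is crossed by $\lambda$ and
carried by $\Theta$, such that $\lambda$ realizes a path going $2k+2$ times
around $\gamma$.

Let $q$ be the length of this closed path $\gamma$, set $r=kq$, and let $Z$ be
the cylinder of level $r$ which contains $\lambda$. Then $\gamma$ is a short
cycle of the graph $\tau$ of $Z$, and it is not a leaf of $\lambda$. Twist in an
annulus parallel to $\gamma$, on the side from which the edges of $\tau$ arrive.
By Lemma~\ref{lem:short}(3), one of the two Dehn twists $T$ about $\gamma$ acts
on the paths of $\tau$ by adding one turn to each passage along $\gamma$. Hence
$TZ\subset Z$, by Lemma~\ref{lem:model}(1). Moreover $\lambda$ has a leaf with a
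finite passage along $\gamma$, so it belongs to only finitely many of the sets
$T^jZ$ with $j\ge0$.

Write $Z=\phi Z_0$ as in Lemma~\ref{lem:model}, and set
\[
\gamma_0=\phi^{-1}\gamma,\qquad T_0=\phi^{-1}T\phi,\qquad X=Z_0-T_0Z_0.
\]
Since $\gamma_0$ is an embedded cycle of a model graph, there are finitely many
possibilities for $\gamma_0$ and for $X$, independently of $\lambda$ and $k$. The
Borel sets $\phi T_0^jX$ with $j\ge0$ are disjoint and contained in $Z$, and one
of them contains $\lambda$. Discard the null set formed by all the images under
$G$ of those $X$ for which $\nu(X)=0$. For the remaining $\lambda$, we have
$\nu(X)\ge c$. By \eqref{eq:twnorm}, $\|\phi T_0^j\|\le C(r+jq)\le Cr$ for
$0\le j\le k$. Lemma~\ref{lem:lip} now gives
\begin{equation}\label{eq:dens}
\nu(Z)\ge\sum_{j=0}^k\nu(\phi T_0^jX)\ge c\,k\,r^{-\delta},
\end{equation}
where $c$ does not depend on $\lambda$ or $k$.

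For each $k$, the remaining laminations are thus covered by cylinders $Z$ of
levels $r\ge k$ which satisfy \eqref{eq:dens}. Two cylinders are either nested or
disjoint, so we can extract a disjoint subcover. Its elements have diameter at
most $C/k$, and
\[
\sum(\operatorname{diam}Z)^\delta\le\frac Ck\sum\nu(Z)\le\frac Ck\,\nu(\LL(S)).
\]
Letting $k$ tend to infinity proves the proposition.
\end{proof}

The space $\LL(S)$ is the union of $E_\infty$, of the sets $E_k$ and of a
countable set. Propositions~\ref{prop:bdd} and~\ref{prop:unbdd} therefore prove
Theorem~\ref{thm:zero}.

\begin{thebibliography}{99}

\bibitem{Bar} A. Baragar, \emph{The exponent for the Markoff--Hurwitz equations},
Pacific J. Math. 182 (1998), 1--21.

\bibitem{BJ} C. J. Bishop, P. W. Jones, \emph{Hausdorff dimension and Kleinian
groups}, Acta Math. 179 (1997), 1--39.

\bibitem{BZ} F. Bonahon, X. Zhu, \emph{The metric space of geodesic laminations
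on a surface II: small surfaces}, Geom. Topol. Monogr. 7 (2004), 509--547.

\bibitem{DOP} F. Dal'bo, J.-P. Otal, M. Peign\'e, \emph{S\'eries de Poincar\'e
des groupes g\'eom\'etriquement finis}, Israel J. Math. 118 (2000), 109--124.

\bibitem{DN} C. Danthony, A. Nogueira, \emph{Measured foliations on nonorientable
surfaces}, Ann. Sci. \'Ecole Norm. Sup. 23 (1990), 469--494.

\bibitem{EGPS} V. Erlandsson, M. Gendulphe, I. Pasquinelli, J. Souto,
\emph{Mapping class group orbit closures for non-orientable surfaces},
arXiv:2110.02644.

\bibitem{Gen} M. Gendulphe, \emph{What's wrong with the growth of simple closed
geodesics on nonorientable hyperbolic surfaces}, arXiv:1706.08798.

\bibitem{Hat} A. Hatcher, \emph{Measured lamination spaces for surfaces, from the
topological viewpoint}, Topology Appl. 30 (1988), 63--88.

\bibitem{HN} Y. Huang, P. Norbury, \emph{Simple geodesics and Markoff quads},
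Geom. Dedicata 186 (2017), 113--148.

\bibitem{Iva} N. V. Ivanov, \emph{Subgroups of Teichm\"uller modular groups},
Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem{Ker} S. P. Kerckhoff, \emph{Simplicial systems for interval exchange
maps and measured foliations}, Ergodic Theory Dynam. Systems 5 (1985), 257--271.

\bibitem{Kha} S. Khan, \emph{Statistical convex-cocompactness for mapping class
groups of non-orientable surfaces}, arXiv:2404.11293.

\bibitem{Mag} M. Magee, \emph{Counting one sided simple closed geodesics on
Fuchsian thrice punctured projective planes}, arXiv:1705.09377.

\bibitem{Mir} M. Mirzakhani, \emph{Growth of the number of simple closed
geodesics on hyperbolic surfaces}, Ann. of Math. 168 (2008), 97--125.

\bibitem{PH} R. C. Penner, J. L. Harer, \emph{Combinatorics of train tracks},
Ann. of Math. Studies 125, Princeton Univ. Press, 1992.

\bibitem{RS} K. Rafi, J. Souto, \emph{Geodesic currents and counting problems},
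Geom. Funct. Anal. 29 (2019), 871--889.

\bibitem{Sch} M. Scharlemann, \emph{The complex of curves on non-orientable
surfaces}, J. London Math. Soc. 25 (1982), 171--184.

\bibitem{ST} A. Skripchenko, S. Troubetzkoy, \emph{On the Hausdorff dimension of
minimal interval exchange transformations with flips}, J. London Math. Soc. 97
(2018), 149--169.

\bibitem{Sul} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and
limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984),
259--277.

\bibitem{Yan} W. Yang, \emph{Statistically convex-cocompact actions of groups
with contracting elements}, Int. Math. Res. Not. (2019), 7259--7323.

\bibitem{ZB} X. Zhu, F. Bonahon, \emph{The metric space of geodesic laminations
on a surface: I}, Geom. Topol. 8 (2004), 539--564.

\end{thebibliography}

\end{document}
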